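\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}

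\begin{document}

\title{\scshape Beyond Landau's exponent on GL(n)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Voronoi formula of an $L$-function of degree $D$ gives the exponent $\frac{D-1}{D+1}$ in the error term for the partial sums of its coefficients.
We first lower this exponent for the Rankin--Selberg $L$-function of any two cusp forms on $\GL(n)$, $n\geq2$, over any number field and with any ramification.
We then lower it for the standard $L$-function on $\GL(n)$ over every number field other than $\Q$, and for products of standard $L$-functions, under the Ramanujan bound on which the classical exponent also depends.
Both results come from a van der Corput method for operators on the Kirillov model.
\\
\\
MSC: 11F30 (Primary), 11F66, 11F70, 11L07
\end{abstract}

\tableofcontents

\section{Introduction}

The oldest use of a Voronoi formula is to estimate the partial sums of the coefficients of an $L$-function.
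Let $L(s)=\sum\lambda(m)m^{-s}$ have degree $D$, and let $M(x)$ be the sum of the residues of $L(s)x^s/s$ on the line $\Re s=1$.
If $\lambda(m)\geq0$, or if $\lambda(m)\ll m^\varepsilon$, Landau's method (\cite{landau,cn,fi}) gives
\begin{equation}\label{landau}
\sum_{m\leq x}\lambda(m)=M(x)+O\big(x^{\frac{D-1}{D+1}+\varepsilon}\big).
\end{equation}
The dual side of the Voronoi formula consists of sums
\begin{equation}\label{S}
S(X,T)=\sum_m\lambda(m)\,e\big(T(m/X)^\beta\big)\,\omega(m/X),
\end{equation}
where $e(x)=\exp(2\pi ix)$, $\omega\in C_c^\infty(0,\infty)$ and $\beta=1/D$.
The exponent in \eqref{landau} is what the trivial bound for $S(X,T)$ yields at the length $X=T^{(D-1)/2}$.
The functional equation detects cancellation only when $X>T^{D/2}$, so any improvement needs further information.

Let $E$ be a number field of degree $d$, and let $\pi,\pi'$ be unitary cuspidal automorphic representations of $\GL_n$ over $E$, with $n\geq2$. We consider two settings:
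\begin{center}
$L(s,\pi\times\tilde\pi')$ with $D=dn^2$,\qquad and\qquad $L(s,\pi)$ with $D=dn$.
\end{center}

When $\lambda(m)$ counts lattice points, the classical theory of exponential sums improves \eqref{landau}. For cusp forms the improvements are recent and in low rank.
Huang \cite{huang} lowered the exponent $3/5$ of Rankin and Selberg for $L(s,f\times f)$ on $\GL_2$, using the factor $\zeta(s)$ of this $L$-function.
Lin and Sun \cite{linsun} lowered the exponent $5/7$ for $\GL_3\times\GL_2$ under the Ramanujan conjecture.
For two distinct forms on $\GL_2$ one needs cancellation at $X=T^{3/2}$, which is shorter than the range of Huang, Sun and Zhang \cite{hsz}.
These works continue those of Jutila \cite{jutila} and Munshi \cite{munshi}, and they rest on Voronoi formulas with additive twists.
Such formulas are due to Miller and Schmid \cite{ms} on $\GL_3$, and to Zhou \cite{zhou} and Corbett \cite{corbett} when the level interacts with the modulus. Their dual sums lengthen quickly with the rank.

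Our first result (Theorem \ref{sum1}) is that, for $n\beta\notin\Z$, the coefficients of $L(s,\pi\times\tilde\pi')$ satisfy
\begin{equation}\label{intro1}
S(X,T)\ll X^{1-\delta}\qquad\text{when}\quad |T|\geq X^\varepsilon\quad\text{and}\quad |T|^{dn(n-1)/2}\leq X^{1-\varepsilon}.
\end{equation}
The application (Theorem \ref{landau1}) is the unconditional estimate
\begin{equation}\label{intro2}
\sum_{m\leq x}\lambda(m)=M(x)+O\big(x^{\frac{D-1}{D+1}-\delta}\big),\qquad\delta=\delta(D)>0,
\end{equation}
for every pair $\pi,\pi'$.
For distinct cuspidal Hecke eigenforms $f,g$ for $\mathrm{SL}_2(\Z)$, holomorphic or not, removing the factor $\zeta(2s)$ gives $\sum_{m\leq x}\lambda_f(m)\lambda_g(m)\ll x^{3/5-\delta}$.
For two cusp forms on $\GL_3$ over $\Q$, of any levels, the exponent is $4/5-\delta$.

Our second result (Theorem \ref{sum2}) is that, for $n\beta\notin\Z$, the coefficients of $L(s,\pi)$ satisfy
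\begin{equation}\label{intro3}
S(X,T)\ll X^{1-\delta}\qquad\text{when}\quad |T|\geq X^\varepsilon\quad\text{and}\quad |T|^{d(n-1)/2}\leq X^{1-\varepsilon}.
\end{equation}
This too is unconditional.
If $\lambda(m)\ll m^\varepsilon$, it gives \eqref{intro2} for $L(s,\pi)$ whenever $E\neq\Q$. It does the same for products of two or more such $L$-functions over any fields (Theorem \ref{landau2}).

To prove \eqref{intro1} we write $S(X,T)$ as a Rankin--Selberg integral in which the test vectors depend on the lattice vector $w$ that is summed in the Eisenstein series.
The integrand becomes a matrix coefficient of an operator $\sum_w\cT_w$, and it is enough to bound the norm of this operator.
The $\cT_w$ do not commute. Along a suitable arithmetic progression of $w$, however, they behave like a polynomial sequence in a nilpotent group, and van der Corput differencing applies.
For \eqref{intro3} the second cusp form is replaced by a Poincar\'e series built from the test function of Godement and Jacquet \cite{gj}. Its invariance under additive translations supplies the operators.

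Several ingredients are borrowed.
Bounding Rankin--Selberg periods through a choice of vectors follows Michel and Venkatesh \cite{mv}.
The use of traces of Sobolev norms is from Bernstein and Reznikov \cite{br}.
The semiclassical view of representations is that of Nelson and Venkatesh \cite{nv}, and vectors localized in the Kirillov model were used by Nelson \cite{nelson} to prove subconvexity on $\GL_n$.
The algebra in Lemma \ref{diffop} goes back to Kostant \cite{kostant}.
No twisted Voronoi formula is needed, and ramification enters only through the choice of a lattice.

Finally, we do not obtain \eqref{intro2} for a single cusp form over $\Q$. There Landau's length $T^{(n-1)/2}$ is exactly the excluded endpoint of \eqref{intro3}, so the exponents $1/3$ on $\GL_2$ and $1/2$ on $\GL_3$ are not improved here.
The numbers $\delta$ are effective but very small.

\section{The first setting}

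\subsection{Automorphic background}\label{background}

Let $\A=E_\infty\times\A_\fin$ be the adele ring of $E$. We write $|\cdot|$ for the module, so that $|z|$ is the absolute value of the norm of $z\in E_\infty$, and $\|\cdot\|$ for a Euclidean, Hilbert or operator norm. Put
$$N=dn,\qquad r=dn(n-1)/2.$$
Let $G=\GL_n$ act on row vectors, with standard basis $e_1,\dots,e_n$. Let $P$ be the stabilizer of $e_n$, let $U$ be the upper triangular unipotent group, and let $[G]=G(E)\backslash G(\A)^1$.
Fix a nontrivial character $\psi$ of $E\backslash\A$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ on $U$.

All $L$-functions are finite parts, written as ordinary Dirichlet series:
$$L(s,\pi)=\sum\lambda_\pi(m)m^{-s},\qquad L(s,\pi\times\tilde\pi')=\sum\lambda_{\pi,\pi'}(m)m^{-s}.$$
We use the Rankin--Selberg theory of \cite{js,cogdell}. In particular the local factors have no poles in $\Re s\geq1$, and the local integrals converge absolutely there. We have $\lambda_{\pi,\pi}(m)\geq 0$ and
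\begin{equation}\label{rs}
|\lambda_{\pi,\pi'}(m)|\leq\lambda_{\pi,\pi}(m)+\lambda_{\pi',\pi'}(m),\qquad\sum_{m\leq x}\lambda_{\pi,\pi}(m)\ll x.
\end{equation}
Indeed, by the local computation in \cite{brumley}, the coefficients of the logarithms satisfy $|a_{\pi,\pi'}|^2\leq a_{\pi,\pi}a_{\pi',\pi'}$ at every prime power. Exponentiating and applying Cauchy--Schwarz gives the first inequality.
It holds for unequal ranks as well, so $\sum_{m\leq x}|\lambda_\pi(m)|\ll x$.

Let $\Sigma$ be a finite set of finite places outside which $\pi,\pi',\psi$ are unramified. A superscript $\Sigma$ means that the Euler factors at $\Sigma$ are removed.
For finite $v\notin\Sigma$, let $W_v,W'_v$ be the normalized spherical Whittaker functions and let $\mathfrak a_v=\cO_v$.
For $v\in\Sigma$, the Kirillov model provides Whittaker functions $W_v,W_v'$ that have the same restriction to $P(E_v)$, take the value $1$ at the identity, and on $P(E_v)$ are supported on $U(E_v)$ times a compact open subgroup.
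Choose a proper nonzero ideal $\mathfrak a_v$ such that $1+\mathfrak a_v\mathrm{M}_n(\cO_v)$ fixes both.

For a smooth vector $\varphi\in\pi_\infty$ with Whittaker function $W_\varphi$, let $\ell_g(\varphi)$ be the value at $g$ of the cusp form with Whittaker function $W_\varphi\prod_vW_v$. Define $\ell'_g$ in the same way for $\pi'$.
Put $\cO=\prod_v\mathfrak a_v^{\oplus n}\subset\A_\fin^n$, and for $g\in G(\A)^1$ put
$$\cL_g=\{vg_\infty:v\in E^n,\ vg_\fin\in\cO\},\qquad\cL_g^+=\{vg_\infty:v\in E^n,\ vg_\fin\in e_n+\cO\}.$$
Then $\cL_g$ is a lattice in $E_\infty^n\cong\R^N$ whose covolume does not depend on $g$, and $\cL^+_g$ is a coset of it. Let $\mathsf s(g)$ be the length of a shortest nonzero vector of $\cL_g$.

Let $\varphi_w,\varphi'_w$ be bounded measurable families of smooth vectors, indexed by $w\in E_\infty^n$ and vanishing for large $w$.
The vector $e_ng_\infty$ is invariant under $P(\A)$ on the left, so the Rankin--Selberg unfolding applies to such families. It gives
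\begin{equation}\label{unfold}
\int_{[G]}\sum_{0\neq w\in\cL^+_g}\ell_g(\varphi_w)\overline{\ell'_g(\varphi'_w)}\dd g
=c\sum_m\lambda^\Sigma_{\pi,\pi'}(m)\int_{U_\infty\backslash G_m}W_{\varphi_{e_ng}}(g)\overline{W_{\varphi'_{e_ng}}(g)}\dd g,
\end{equation}
where $G_m=\{g\in G_\infty:|\det g|=m\}$. Here $c>0$, because the local integrals at $\Sigma$ are positive constants.

We need two facts about the archimedean Kirillov model.
The integral $\int_{U_\infty\backslash P_\infty}|W_\varphi|^2$ defines a $G_\infty$-invariant norm, which we take to be $\|\varphi\|^2$ (\cite{js,baruch}).
Every smooth $\psi$-equivariant function on $P_\infty$ with compact support modulo $U_\infty$ is the restriction of some $W_\varphi$ (\cite{jacquet,kemarsky}; for several places, take completed tensor products).

\begin{lemma}\label{cusp}
For $0<\epsilon\leq1$ we have $\int_{\mathsf s(g)\leq\epsilon}|\ell_g(\varphi)|^2\dd g\ll\epsilon^N\|\varphi\|^2$, uniformly in $\varphi$.
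\end{lemma}

\begin{proof}
Majorize the indicator function by the number of nonzero $w\in\cL_g$ with $\|w\|\leq\epsilon$, and unfold.
In place of $\lambda^\Sigma_{\pi,\pi}(m)$ we get numbers $c(m)\geq0$, indexed by positive rationals. Their Dirichlet series is $L^\Sigma(s,\pi\times\tilde\pi)$ times finitely many local integrals that converge at $s=1$. Hence $\sum_{m\leq x}c(m)\ll x$ for all $x>0$.

Write $g=zpk$ with $z$ central, $p\in P_\infty$ and $k$ in the standard maximal compact subgroup. The measure is $|\det p|^{-1}\dd p\dd^\times z\dd k$.
Put $x=C\epsilon^N|\det p|$ with a large constant $C$. The set of $z$ with $\|z\|\leq\epsilon$ and $|z|^n|\det p|=m$ is empty for $m>x$, and otherwise has measure $\ll(1+\log(x/m))^{d-1}$.
The sum over $m$ is therefore $O(x)$, and the total is $\ll\epsilon^N\iint|W_\varphi(pk)|^2\dd p\dd k\ll\epsilon^N\|\varphi\|^2$.
\end{proof}

From now on $X$ is large, $K$ is a fixed large integer, and $R,V$ are parameters. We assume that
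\begin{equation}\label{parameters}
\eta=X^{-1/K},\qquad h=1/R,\qquad X=V^NR^r,\qquad R\geq\eta^{-4},\qquad V\geq\eta^{-2N^2-6}.
\end{equation}
A quantity is \emph{negligible} if it is $O(X^{-A})$ for every $A$.

Let $\Omega\geq0$ be the Casimir operator of the maximal compact subgroup, and put $\Delta=(1+h^2\Omega)^r$.
The representation $\pi_\infty$ embeds in a principal series, which is a space of sections over a flag manifold of real dimension $r$. Weyl's law on that manifold gives $\operatorname{tr}\Delta^{-2}\ll R^r$.
Let $\|\ell_g\|$ denote the norm of the functional $\ell_g\circ\Delta^{-1}$. Summing over an orthonormal basis and using Lemma \ref{cusp}, we get
\begin{equation}\label{trace}
\int_{[G]}\|\ell_g\|^2\dd g\ll R^r,\qquad\int_{\mathsf s(g)\leq\epsilon}\|\ell_g\|^2\dd g\ll\epsilon^NR^r.
\end{equation}

We identify $\varphi\otimes\overline{\varphi'}$ with the operator $\langle\cdot,\varphi'\rangle\varphi$. If $\cT$ is a finite sum of such tensors of smooth vectors, then
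\begin{equation}\label{interpolation}
|(\ell_g\otimes\overline{\ell'_g})(\cT)|\leq\|\ell_g\|\,\|\ell'_g\|\,\|\Delta\cT\Delta\|
\leq\|\ell_g\|\,\|\ell'_g\|\,\|\cT\|^{1/2}\|\Delta^2\cT\Delta^2\|^{1/2}.
\end{equation}
The second inequality holds because $(\Delta\cT\Delta)(\Delta\cT\Delta)^*$ and $(\Delta^2\cT\Delta^2)\cT^*$ have the same nonzero eigenvalues.
By Riemann sums, \eqref{interpolation} extends to integrals of continuous, compactly supported families of such tensors.

\subsection{The Kirillov model}

Let $\bar B$ be the lower triangular subgroup of $\GL_{n-1}(E_\infty)\subset P_\infty$. It has real dimension $r$.
Write its elements near the identity as $\bar u\exp(t)$, with $\bar u$ unipotent and $t$ diagonal. In these coordinates the right Haar measure is Lebesgue measure, and we identify a neighbourhood of the identity with a small ball $\cB\subset\R^r$.
Put
$$a=\diag(R^{n-1},\dots,R,1).$$
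For $f\in C_c^\infty(\cB)$, let $\iota f\in\pi_\infty$ be the smooth vector whose Whittaker function on $P_\infty$ is
$$W_f(uab)=c_R\,\psi(u)f(b)\qquad(u\in U_\infty,\ b\in\cB),$$
and is zero elsewhere on $P_\infty$. The constant $c_R>0$ is chosen to make $\iota$ an isometry.
We extend $\iota$ to $L^2(\R^r)$ by first restricting to $\cB$. Define $\iota'$ in the same way for $\pi'$.

\begin{lemma}\label{diffop}
For $Y\in\operatorname{Lie}G_\infty$ and $f\in C_c^\infty(\cB)$ we have $h\,\pi(Y)\iota f=\iota D_Yf$, where $D_Y=\sum_\kappa c_\kappa(b,h)(h\partial)^\kappa$ is a differential operator of bounded order. The coefficients and all their derivatives in $b$ are bounded uniformly in $h$.
\end{lemma}

\begin{proof}
Put $\tilde W(g)=W_{\iota f}(ag)$ on $G_\infty$. Differentiation on the left is a right action of the enveloping algebra, and the right derivative of $\tilde W$ along $Y$ at $p\in P_\infty$ is $(\tilde W\cdot\operatorname{Ad}(p)Y)(p)$.
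The complexified Lie algebra is a sum of $d$ copies of $\mathfrak{gl}_n(\mathbb C)$. It is enough to treat $h\tilde W\cdot E_{ij}$ for the matrix units of one copy.
The element $E_{i,i+1}$ acts on $\tilde W$ by a scalar $cR$ with $c\neq0$ fixed, the $E_{ij}$ with $j>i+1$ act by zero, and the centre of the enveloping algebra acts by fixed scalars.
The $E_{ij}$ with $j\leq i<n$ are vector fields on $\bar B$. Only the last row remains.

Filter the enveloping algebra by $\deg E_{ij}=1+i-j$. Let $\mathcal Q$ be its quotient by the right ideal generated by the $E_{i,i+1}-1$ and the $E_{ij}$ with $j>i+1$.
By the Poincar\'e--Birkhoff--Witt theorem, $\operatorname{gr}\mathcal Q$ is the ring of polynomials on the matrices $x$ with $x_{i,i+1}=1$ and $x_{ij}=0$ for $j>i+1$.
The coefficients of $\det(t-x)$ are the symbols of central elements. Expanding along the last row gives
$$\det(t-x)=t\,q_{n-1}(t)-\sum_{j=1}^nx_{nj}\,q_{j-1}(t),$$
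where $q_j$ is the characteristic polynomial of the upper left $j\times j$ block.
As $q_j$ is monic of degree $j$, we can solve for $x_{nn},\dots,x_{n1}$ in turn. So $\operatorname{gr}\mathcal Q$ is generated by the symbols of central elements and the $x_{ij}$ with $j\leq i<n$.

By induction on the degree, $E_{nj}$ is equal in $\mathcal Q$ to a sum of terms $\zeta\mathsf m$. Here $\zeta$ is central, and $\mathsf m$ is a monomial in the $E_{ik}$ with $k\leq i<n$ such that $\deg\mathsf m\leq1+n-j$.
Apply the automorphism $E_{ij}\mapsto(cR)^{i-j}E_{ij}$, which fixes the centre.
It follows that $h\tilde W\cdot E_{nj}$ is a fixed linear combination of the terms
$$R^{\deg\mathsf m-(1+n-j)}\,h^{l}\,\tilde W\cdot\mathsf m,$$
where $l$ is the number of factors of $\mathsf m$. No positive power of $R$ occurs.
\end{proof}

Let $\cA$ be the class of semiclassical Weyl quantizations on $L^2(\R^r)$, with parameter $h$, of symbols that are bounded together with all their derivatives, uniformly in $X$.
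We write $A=O_\cA(\epsilon)$ if $A/\epsilon\in\cA$. For a family depending on a real parameter $s$, these conditions are understood to include all derivatives in $s$.
We use the following facts \cite[Chapter 4]{zworski}.
Operators in $\cA$ have bounded norm. If $A,B\in\cA$, then $AB\in\cA$ and $[A,B]=O_\cA(h)$. The symbol of $AB$ is $O(h^\infty)$ locally wherever that of $A$ or $B$ is.

\begin{lemma}\label{bch}
Let $A,B\in\cA$ with $A$ self-adjoint, let $|t|\leq\eta/h$, and fix $M\geq1$.
\begin{enumerate}
\item[(i)] We have $e^{itA}Be^{-itA}=\sum_{k<M}\frac1{k!}(it\operatorname{ad}A)^kB+O(\eta^M)$, and the $k$-th term is $O_\cA(\eta^k)$.
\item[(ii)] If $B$ is self-adjoint, then $e^{itA}e^{itB}=e^{itH}+O(|t|\eta^M)$, where $itH$ is the Baker--Campbell--Hausdorff series truncated after degree $M$. If $A+B=O_\cA(\epsilon)$, then $H=A+B+O_\cA(\eta\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
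Part (i) is Taylor's formula, since conjugation by a unitary operator preserves the norm of the remainder.

For (ii), replace $A,B$ by $\tau A,\tau B$ with $0\leq\tau\leq1$. A Lie monomial of degree $k$ in $itA,itB$ is $O_\cA(|t|\eta^{k-1})$.
By (i), the logarithmic derivatives in $\tau$ of the two unitary operators being compared are Lie polynomials up to $O(|t|\eta^M)$.
Their terms of degree at most $M$ agree by the formal identity. Now integrate over $\tau$.
The last claim holds because every term of degree at least $2$ contains $[A,B]=[A,A+B]$.
\end{proof}

Fix nonzero functions $\chi\geq0$ in $C_c^\infty(\cB)$ and $\varrho\geq0$ in $C_c^\infty(\R^r)$. Fix also $\chi_1\in C_c^\infty(\cB)$ and $\varrho_1\in C_c^\infty(\R^r)$, equal to $1$ near $\supp\chi$ and $\supp\varrho$ respectively. Put
$$f_\nu(b)=\chi(b)e^{i\nu\cdot b},\qquad C=\int_{\R^r}\varrho(h\nu)\,f_\nu\otimes\overline{f_\nu}\dd\nu=(2\pi)^r\chi\,\varrho(-ih\partial)\,\chi\in\cA.$$
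Call an operator $B$ of bounded norm \emph{localized} if $AB$ is negligible for every $A\in\cA$ whose symbol is $O(h^\infty)$ on a fixed neighbourhood of $\supp\chi\times\supp\varrho$.
The operator $C$ is localized. By Lemma \ref{bch}(i), the property survives left multiplication by elements of $\cA$ and by the operators $e^{itA}$ of that lemma.

\begin{lemma}\label{model}
There are self-adjoint operators $P_Y=O_\cA(\|Y\|)$, linear in $Y\in\operatorname{Lie}G_\infty$, such that
$$\pi(\exp Y)\,\iota B-\iota\,e^{iP_Y/h}B$$
is negligible whenever $\|Y\|\leq\eta$ and $B$ is localized.
\end{lemma}

\begin{proof}
The operator $Q=\chi_1\varrho_1(-ih\partial)$ maps $L^2(\R^r)$ to $C_c^\infty(\cB)$. Since $\pi$ is unitary, $P_Y=-iQ^*D_YQ$ is self-adjoint.
The operators $B_\tau=e^{i\tau P_Y/h}B$ with $0\leq\tau\leq1$ are localized, and
$$\frac{\mathrm d}{\mathrm d\tau}\,\pi(\exp(-\tau Y))\,\iota QB_\tau=\frac1h\,\pi(\exp(-\tau Y))\,\iota\,(QQ^*-1)D_YQB_\tau.$$
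The symbols of $(QQ^*-1)D_YQ$ and $1-Q$ are $O(h^\infty)$ near $\supp\chi\times\supp\varrho$. Thus the derivative is negligible, and $Q$ may be removed at $\tau=0$ and $\tau=1$.
\end{proof}

\subsection{Van der Corput's method for operators}

\begin{lemma}\label{vdc}
Let $H(s)=H_0(s)+O_\cA(\eta)$ be a self-adjoint family in $\cA$, for $s$ in a fixed neighbourhood of $0$. Suppose that $H_0(s)$ is multiplication by a function with $|\partial_s^kH_0(0)|\gg1$ on $\R^r$ for $1\leq k\leq K+1$.
Let
$$\eta^{-2}\leq t\leq\eta/h,\qquad X^{-1}\leq\sigma\leq\eta^6,\qquad J=\lfloor\eta/\sigma\rfloor.$$
Then, with $\delta_1=2^{-K}/K$,
$$\Big\|\frac1J\sum_{j=1}^Je^{itH(j\sigma)}\Big\|\ll X^{-\delta_1}.$$
\end{lemma}

\begin{proof}
Write $U_j=e^{itH(j\sigma)}$. For distinct $u,u'=O(\eta)$, Lemma \ref{bch}(ii) gives
\begin{equation}\label{difference}
e^{-itH(s+u')}e^{itH(s+u)}=e^{it|u-u'|H_1(s)}+O(X^{-2}),\qquad H_1=\pm\partial_sH_0+O_\cA(\eta).
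\end{equation}

Suppose first that $t\leq\eta^{-5}$, so that $t\sigma\leq\eta$. By \eqref{difference},
$$U_{j+1}-U_j=it\sigma\,U_j\big(\partial_sH_0(0)+O(\eta)\big).$$
The operator $\partial_sH_0(0)$ has a bounded inverse. Summing over $j$ gives $\|\sum U_j\|\ll(t\sigma)^{-1}+\eta J\ll\eta J$.

Suppose next that $t>\eta^{-5}$. Put $q=\lceil\eta^3/\sigma\rceil$ and $L=\lfloor1/\eta\rfloor$.
Then $\sum_jU_j=\sum_jA_j+O(\eta J)$, where $A_j=L^{-1}\sum_{l\leq L}U_{j+ql}$.
Cauchy--Schwarz gives $\|\sum A_j\|^2\leq J\|\sum A_j^*A_j\|$, and therefore
$$\Big\|\frac1J\sum_jU_j\Big\|^2\ll\eta+\max_{l\neq l'}\Big\|\frac1J\sum_jU_{j+ql'}^*U_{j+ql}\Big\|.$$
By \eqref{difference}, the last sum has the original form. In it $H_0$ is replaced by $\pm\partial_sH_0$, and $t$ by a number between $t\eta^3$ and $t\eta$. This number is still at least $\eta^{-2}$.
Since $t\leq X=\eta^{-K}$, at most $K$ such steps lead to the first case. The resulting bound is $O(\eta^{2^{-K}})$.
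\end{proof}

\subsection{The unfolded side}\label{unfolded}

Fix a real $\beta$ with $n\beta\notin\Z$. Choose $\alpha\in E_\infty$ such that
\begin{equation}\label{alpha}
\partial_s^k\,|1+s\alpha|^{n\beta}\big|_{s=0}\neq0\qquad(1\leq k\leq K+2).
\end{equation}
This is possible. Indeed $|1+s\alpha|^{n\beta}=\prod_{i}(1+s\alpha_i)^{n\beta}$ for small $s$, where the $\alpha_i$ are the $d$ complex embeddings of $\alpha$. The coefficient of $s^k$ is a polynomial in $\alpha$ that contains the nonzero term $\binom{n\beta}k\alpha_1^k$.

For $w\in E_\infty^n$ with invertible last entry, write
$$w=z\cdot(y,1),\qquad g_w=z\begin{pmatrix}1_{n-1}&0\\y&1\end{pmatrix},\qquad\mu_w(b)=|z/V|^n\,|\det b|.$$
Thus $e_ng_w=w$ and $|\det(abg_w)|=X\mu_w(b)$.
For a small fixed $c_0>0$, let $\cZ$ be the set of $tz_1$ with $t\in[1-c_0,1+c_0]$, $|z_1|=1$ and $\|z_1-1\|\leq c_0$. Define
$$\cC=\{w:z/V\in\cZ,\ \|y\|\leq\eta^2\},\qquad\cV=V^N\eta^{2(N-d)}\asymp\operatorname{vol}\cC.$$
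We take $c_0$ small in terms of $\alpha,\beta,K$, and then $\cB$ small in terms of $c_0$.
For now $\omega$ is real and supported in a neighbourhood of $1$ that is also small in terms of $c_0$.

Functions of $b$ such as $\mu_w$ will be used as multiplication operators on $L^2(\R^r)$. We extend them by composing with a fixed smooth map $\R^r\to\cB$ that is the identity near $\supp\chi_1$ and constant outside a compact set.

Put $\kappa(x)=\omega(x)e(Tx^\beta)$ and
$$\cT_w=\pi(g_w)^{-1}\,\iota\,\kappa(\mu_w)\,C\,\iota'^*\,\pi'(g_w),\qquad
I=\int_{[G]}\sum_{w\in\cL^+_g\cap\cC}(\ell_g\otimes\overline{\ell'_g})(\cT_w)\dd g.$$
Let $S^\Sigma(X,T)$ be the sum \eqref{S} with the coefficients $\lambda^\Sigma_{\pi,\pi'}$.

\begin{lemma}\label{left}
We have $I=c\,X^{-1}\cV R^r\,S^\Sigma(X,T)$ with a constant $c>0$.
\end{lemma}

\begin{proof}
Apply \eqref{unfold} to $\varphi_w=\pi(g_w)^{-1}\iota(\kappa(\mu_w)f_\nu)$ and $\varphi'_w=\pi'(g_w)^{-1}\iota'f_\nu$, for $w\in\cC$.
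Write $g=pg_w$ with $p\in P_\infty$. The measure on $U_\infty\backslash G_m$ is a constant times $|\det p|^{-1}\dd p\dd z_1\dd y$, where $z_1=z/|z|^{1/d}$.
Only $p=ab$ contributes, and then $\mu_w(b)=m/X$.
If $m/X\in\supp\omega$ and $b\in\cB$, the restriction on $|z|$ in the definition of $\cC$ holds automatically.
So the integral over $U_\infty\backslash G_m$ is a positive constant times
$$\kappa(m/X)\,\eta^{2(N-d)}R^{-r}\int_\cB\chi(b)^2|\det b|^{-1}\dd b.$$
Integration against $\varrho(h\nu)\dd\nu$ multiplies this by a constant times $R^r$. Finally, $\eta^{2(N-d)}=X^{-1}\cV R^r$.
\end{proof}

\subsection{The lattice side}

Call $g\in[G]$ \emph{good} if $\mathsf s(g)\geq\eta^{2N}$, and \emph{bad} otherwise.
For every $g$, counting by successive minima gives $\#(\cL_g^+\cap\cC)\ll V^N+(V/\mathsf s(g))^{N-1}$. Summing \eqref{trace} over dyadic ranges of $\mathsf s(g)$, we get
\begin{equation}\label{bad}
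\int_{g\text{ bad}}\#(\cL_g^+\cap\cC)\,\|\ell_g\|^2\dd g\ll\eta^{2N}V^NR^r\leq\eta^2\cV R^r.
\end{equation}

Put $Z=\eta^{-2N^2}$, $\sigma=Z/V$ and $J=\lfloor\eta/\sigma\rfloor$. By \eqref{parameters}, we have $X^{-1}\leq\sigma\leq\eta^6$.

\begin{lemma}\label{progression}
Let $g$ be good. Then every point of $E_\infty^n$ lies within $O(\eta^2Z)$ of $\cL_g$, and $\#(\cL_g^+\cap\cC)\ll\cV$.
There is a vector $\theta=\alpha e_n+O(\eta^2)$ with the following property. If $w(s)=w+sV\theta$, then any operators $A_w$ of bounded norm satisfy
$$\Big\|\sum_{w\in\cL_g^+\cap\cC}A_w\Big\|\ll\cV\Big(\eta+\sup_{w\in\cC}\Big\|\frac1J\sum_{j=1}^JA_{w(j\sigma)}\Big\|\Big).$$
\end{lemma}

\begin{proof}
By Minkowski's second theorem, the covering radius of $\cL_g$ is $\ll\mathsf s(g)^{1-N}\leq\eta^2Z$. This gives the first two claims and lets us choose $\theta$ with $Z\theta\in\cL_g$. Then $w(j\sigma)=w+jZ\theta$ lies in $\cL_g^+$ when $w$ does.

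For $j\leq J$, this translation changes $z/V$ by $O(\eta)$ and $y$ by $O(\eta^3)$. So $\cC$ and its translate differ only within a boundary layer of volume $O(\eta\cV)$.
Since $Z\leq\eta^3V$, the layer contains $O(\eta\cV)$ points of $\cL_g^+$. Now average over $j$.
\end{proof}

\begin{lemma}\label{right}
If $R=|T|/\eta$, then $I\ll X^{-\delta_1/2}\,\cV R^r$.
\end{lemma}

\begin{proof}
The operator $\Delta^2$ is a polynomial in the elements $hY$, and $g_w$ is bounded modulo the centre. Also $h|T|\leq1$. Lemma \ref{diffop} therefore gives
\begin{equation}\label{sobolev}
\|\Delta^2\cT_w\Delta^2\|\ll1.
\end{equation}
By \eqref{interpolation}, \eqref{bad} and Cauchy--Schwarz, the bad $g$ contribute $O(\eta^2\cV R^r)$.

Let $g$ be good, let $w\in\cC$, and let $w(s)$ be as in Lemma \ref{progression}.
Modulo the centre, $g_{w(s)}^{-1}=\exp Y(s)$, where $Y(s)$ and all its derivatives are $O(\eta^2)$.
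Let $P(s),P'(s)=O_\cA(\eta^2)$ be the operators attached to $Y(s)$ by Lemma \ref{model}, for $\pi$ and $\pi'$.
Both $C$ and $\kappa(\mu_{w(s)})C$ are localized, because $|T|=\eta/h$. So, up to a negligible error,
$$\cT_{w(s)}=\zeta(s)\,\iota\,e^{iP(s)/h}\,e\big(T\mu_{w(s)}^\beta\big)\,\omega(\mu_{w(s)})\,C\,e^{-iP'(s)/h}\,\iota'^*,$$
where the scalar $\zeta(s)$ comes from the central characters.

For $0\leq s\leq\eta$, the factors $\zeta(s)$ and $\omega(\mu_{w(s)})$ differ from their values at $s=0$ by $O(\eta)$. By Lemma \ref{bch}(i), $\omega(\mu_w)C$ commutes with $e^{-iP'(s)/h}$ up to $O(\eta)$.
Both $P(s)/h$ and $P'(s)/h$ are $|T|\cdot O_\cA(\eta)$. Two applications of Lemma \ref{bch}(ii) now give
$$\cT_{w(s)}=\zeta(0)\,\iota\,e^{i|T|H(s)}\,\omega(\mu_w)\,C\,\iota'^*+O(\eta),$$
where
$$H(s)=\pm2\pi\,|z/V+s\alpha|^{n\beta}\,|\det b|^\beta+O_\cA(\eta).$$
As $z/V$ and $b$ are close to the identity, \eqref{alpha} shows that Lemma \ref{vdc} applies with $t=|T|$. By Lemma \ref{progression},
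$$\Big\|\sum_{w\in\cL_g^+\cap\cC}\cT_w\Big\|\ll X^{-\delta_1}\cV.$$
With \eqref{interpolation} and \eqref{sobolev}, the integrand of $I$ is $\ll X^{-\delta_1/2}\cV\|\ell_g\|\|\ell'_g\|$. The lemma follows from \eqref{trace}.
\end{proof}

\subsection{The theorem}

\begin{theorem}\label{sum1}
Let $\pi,\pi'$ be unitary cuspidal automorphic representations of $\GL_n$, $n\geq2$, over a number field of degree $d$. Let $\omega\in C_c^\infty(0,\infty)$, let $\beta\in\R$ with $n\beta\notin\Z$, and let $\varepsilon>0$.
There is $\delta=\delta(n,d,\varepsilon)>0$ such that
$$\sum_m\lambda_{\pi,\pi'}(m)\,e\big(T(m/X)^\beta\big)\,\omega(m/X)\ll X^{1-\delta}$$
for $X\geq1$ and all real $T$ with $|T|\geq X^\varepsilon$ and $|T|^{dn(n-1)/2}\leq X^{1-\varepsilon}$.
The implied constant depends on $\pi,\pi',\beta,\varepsilon$, the support of $\omega$, and finitely many derivatives of $\omega$.
\end{theorem}

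\begin{proof}
We first treat $S^\Sigma(X,T)$. Using a finite partition of unity, and replacing $(X,T)$ by $(cX,c^\beta T)$, we may assume that $\omega$ is as in Section \ref{unfolded}.
Put $R=|T|/\eta$ and define $V$ by $X=V^NR^r$. Then $R\geq X^\varepsilon$ and $V^N\geq X^{\varepsilon-r/K}$, so \eqref{parameters} holds when $K$ is large in terms of $n,d,\varepsilon$.
Lemmas \ref{left} and \ref{right} give $S^\Sigma(X,T)\ll X^{1-\delta_1/2}$.

Let $\sum b(k)k^{-s}$ be the product of the Euler factors at $\Sigma$, so that $S(X,T)=\sum_kb(k)S^\Sigma(X/k,T)$.
By the bounds of Luo, Rudnick and Sarnak \cite{lrs}, extended to ramified places in \cite{muellerspeh}, this series converges absolutely for $\Re s>1-2/(n^2+1)$.
For $k\leq X^{\varepsilon/2}$ use the bound just proved, with $\varepsilon/2$ in place of $\varepsilon$. For larger $k$ use $S^\Sigma(X/k,T)\ll X/k$, which follows from \eqref{rs}.
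\end{proof}

\section{Application}\label{application}

We now insert Theorem \ref{sum1} into the Voronoi formula.
Let $L(s)=\sum\lambda(m)m^{-s}$ be a Rankin--Selberg $L$-function or a product of standard $L$-functions, of degree $D\geq2$.
It has polynomial growth in vertical strips, its finitely many poles lie on $\Re s\in\{0,1\}$, and $\sum_{m\leq x}|\lambda(m)|\ll x^{1+\varepsilon}$. Its functional equation is
$$L(s)=\gamma(s)\overline{L(1-\bar s)},\qquad\gamma(s)=\epsilon_L\,q^{\frac12-s}\prod_{j=1}^D\frac{\Gamma_\R(1-s+\bar\mu_j)}{\Gamma_\R(s+\mu_j)},\qquad\Re\mu_j>-1.$$
Put $A(x)=\sum_{m\leq x}\lambda(m)$ and $\vartheta=\frac{D-1}{D+1}$.
The following reduction is well known in substance; compare \cite{fi,huang,linsun}.

\begin{proposition}\label{voronoi}
Let $\beta=1/D$ and $\delta_0>0$. Suppose that, for every $\omega$, we have $S(X,T)\ll X^{1-\delta_0}$ whenever $\big|\frac{\log|T|}{\log X}-\frac2{D-1}\big|\leq\delta_0$.
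Then there is $\delta=\delta(D,\delta_0)>0$ such that, with $\tau=x^{\vartheta-1-\delta}$,
$$\int_\R\phi(v)A(xe^{\tau v})\dd v=M(x)+O(x^{\vartheta-\delta+\varepsilon})$$
for every fixed $\phi\in C_c^\infty(\R)$ of integral $1$.
\end{proposition}

\begin{proof}
Put $\Phi(s)=\int\phi(v)e^{vs}\dd v$. The left side equals $\frac1{2\pi i}\int_{(2)}L(s)\Phi(\tau s)x^s\frac{\mathrm ds}s$.
Move the line to $\Re s=-\frac12$. The residues give $M(x)+O(x^{1+\varepsilon}\tau)$. By the functional equation, what remains is
$$\sum_m\frac{\overline{\lambda(m)}}m\,\frac1{2\pi i}\int_{(-1/2)}\gamma(s)\Phi(\tau s)(mx)^s\frac{\mathrm ds}s.$$
Apply a smooth dyadic partition of unity in $m$. Moving the line far to the left shows that only the ranges $m\asymp X$ with $X\leq x^{\vartheta+(D+1)\delta}$ matter.

The inner expression is $\int\phi(v)\mathcal J(mxe^{\tau v})\dd v$, where $\mathcal J(u)=\frac1{2\pi i}\int\gamma(s)u^s\frac{\mathrm ds}s$. The contour here follows $\Re s=2$ at large heights and passes to the left of all poles.
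Stirling's formula and stationary phase give the classical expansion (\cite{cn,fi})
$$\mathcal J(u)=u^{\frac{D-1}{2D}+ic_1}\Big(\sum_\pm c_\pm\,e(\pm c_2u^{1/D})+O(u^{-1/D})\Big)\qquad(u\geq1),$$
with constants $c_1\in\R$, $c_2>0$ and $c_\pm$.
So the range $m\asymp X$ contributes
$$\ll x^{\vartheta}\,(X/x^\vartheta)^{\frac{D-1}{2D}}\Big(\sup_{|T|\asymp(xX)^{1/D}}\frac{|S(X,T)|}X+x^{-1/D+\varepsilon}\Big)$$
for a fixed $\omega$. When $X=x^\vartheta$ we have $(xX)^{1/D}=X^{2/(D-1)}$.
Choose $c>0$ small in terms of $D$ and $\delta_0$. Use the trivial bound for $X\leq x^{\vartheta-c}$, and the hypothesis for larger $X$. If $\delta$ is small enough, both give $O(x^{\vartheta-\delta})$.
\end{proof}

\begin{theorem}\label{landau1}
Let $\pi,\pi'$ be unitary cuspidal automorphic representations of $\GL_n$, $n\geq2$, over a number field of degree $d$, and put $D=dn^2$. There is $\delta=\delta(D)>0$ such that
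$$\sum_{m\leq x}\lambda_{\pi,\pi'}(m)=M(x)+O_{\pi,\pi'}\big(x^{\frac{D-1}{D+1}-\delta}\big).$$
Here $M(x)=0$ unless $\pi'\cong\pi\otimes|\det|^{it}$ for some real $t$.
\end{theorem}

\begin{proof}
We have $n/D\notin\Z$ and $dn(n-1)\leq D-2$. So Theorem \ref{sum1} supplies the hypothesis of Proposition \ref{voronoi}.

If $\pi'=\pi$, then $A(x)$ is nondecreasing. Taking $\phi\geq0$ with support first in $[0,1]$ and then in $[-1,0]$ proves the theorem in this case.
For a general pair, \eqref{rs} and the case just proved give
$$\sum_{x<m\leq x+y}|\lambda_{\pi,\pi'}(m)|\ll y+x^{\vartheta-\delta+\varepsilon}\qquad(0<y\leq x).$$
With $y\asymp x\tau$, this removes the smoothing in Proposition \ref{voronoi}.
\end{proof}

\section{The second setting}

We turn to the standard $L$-function, for which much shorter sums can be treated.

\begin{theorem}\label{sum2}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$, $n\geq2$, over a number field of degree $d$. Let $\omega,\beta,\varepsilon$ be as in Theorem \ref{sum1}. There is $\delta=\delta(n,d,\varepsilon)>0$ such that
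$$\sum_m\lambda_\pi(m)\,e\big(T(m/X)^\beta\big)\,\omega(m/X)\ll X^{1-\delta}$$
for $X\geq1$ and all real $T$ with $|T|\geq X^\varepsilon$ and $|T|^{d(n-1)/2}\leq X^{1-\varepsilon}$. The implied constant has the same dependence as in Theorem \ref{sum1}.
\end{theorem}

\begin{theorem}\label{landau2}
For $1\leq i\leq k$, let $\pi_i$ be a unitary cuspidal automorphic representation of $\GL_{n_i}$ over a number field $E_i$, where $n_i\geq2$ or $E_i=\Q$. Assume that $\lambda_{\pi_i}(m)\ll m^\varepsilon$ for every $\varepsilon>0$.
Put $\prod_iL(s,\pi_i)=\sum\lambda(m)m^{-s}$ and $D=\sum_in_i[E_i:\Q]$.
Unless $k=1$ and $E_1=\Q$, there is $\delta=\delta(D)>0$ such that
$$\sum_{m\leq x}\lambda(m)=M(x)+O\big(x^{\frac{D-1}{D+1}-\delta}\big).$$
\end{theorem}

We keep the notation of Section 2, but now take
$$R=|T|^{1/n}.$$
Under the hypotheses of Theorem \ref{sum2} we have $R\geq X^{\varepsilon/n}$ and $V^N\geq X^\varepsilon$. So \eqref{parameters} holds for large $K$.

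\subsection{A Poincar\'e series}

Let $\Psi$ be the indicator function of $1+\prod_v\mathfrak a_v\mathrm M_n(\cO_v)$ in $\mathrm M_n(\A_\fin)$. Define
$$W^0(g)=|\det g|^{\frac{n-1}2}\int_{U(\A_\fin)}\Psi(ug)\overline{\psi(u)}\dd u\qquad(g\in G(\A_\fin)).$$
At $v\notin\Sigma$ its local factor is right invariant under $G(\cO_v)$. Its value at $\diag(t_1,\dots,t_n)$ is $|t_1|^{(n-1)/2}$ if $t_1\in\cO_v$ and $t_2,\dots,t_n$ are units, and is zero otherwise.
At $v\in\Sigma$ it is supported on $U(E_v)(1+\mathfrak a_v\mathrm M_n(\cO_v))$.
By Shintani's formula we have, up to positive constants,
\begin{equation}\label{local}
\int\Big(\prod_vW_v\Big)\overline{W^0}\,|\det|^s=L^\Sigma(s,\pi),\qquad\int|W^0|^2|\det|^s=\zeta_E^\Sigma(s).
\end{equation}
Both integrals are over $U(\A_\fin)\backslash G(\A_\fin)$.

For $g\in G(\A)^1$, $w=vg_\infty\in\cL_g^+\cap\cC$ and $f\in C_c^\infty(\cB)$, define the finite sum
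$$\Theta_w(g;f)=\sum_{\substack{\gamma\in U(E)\backslash G(E)\\ e_n\gamma=v}}W^0(\gamma g_\fin)\,W_f(\gamma g_\infty g_w^{-1}).$$
Note that $\gamma g_\infty g_w^{-1}$ lies in $P_\infty$, and that $W^0(\gamma g_\fin)$ vanishes unless $e_n\gamma g_\infty\in\cL_g^+$.
Define a distribution on $\R^r$, and its norm, by
$$\cF_{g,w}(f)=\Theta_w\big(g;e(-T\mu_w^\beta)\chi_1f\big),\qquad
\|\cF_{g,w}\|^2=\int_{\R^r}\frac{|\cF_{g,w}(e^{i\nu\cdot b})|^2}{(1+h^2\|\nu\|^2)^{2r}}\dd\nu.$$
Up to a constant, this is the norm of $\cF_{g,w}\circ\Delta_0^{-1}$ on $L^2(\R^r)$, where $\Delta_0=(1-h^2\sum\partial_i^2)^r$. Put
$$I_0=\int_{[G]}\sum_{w\in\cL_g^+\cap\cC}\int_{\R^r}\varrho(h\nu)\,\ell_g\big(\pi(g_w)^{-1}\iota f_\nu\big)\,\overline{\cF_{g,w}\big(\omega(\mu_w)f_\nu\big)}\dd\nu\dd g.$$
From now on $S^\Sigma(X,T)$ has the coefficients $\lambda^\Sigma_\pi$.

\begin{lemma}\label{poincare}
We have $I_0=c\,X^{-1}\cV R^r\,S^\Sigma(X,T)$ with a constant $c>0$, and
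\begin{equation}\label{parseval}
\int_{[G]}\sum_{w\in\cL_g^+\cap\cC}\|\cF_{g,w}\|^2\dd g\ll\cV R^r.
\end{equation}
\end{lemma}

\begin{proof}
In $I_0$, the sums over $w$ and $\gamma$ combine to a sum over $U(E)\backslash G(E)$. Unfolding replaces the cusp form by its Whittaker function.
The finite places give the first integral in \eqref{local}, and the archimedean integral is the one computed in Lemma \ref{left}.

For \eqref{parseval}, first unfold the sum over $w$. This leaves the squared norm, on $P(E)\backslash G(\A)^1$, of a sum over $U(E)\backslash P(E)$ of translates of a $\psi$-equivariant function.
The $\psi$-Whittaker coefficient of such a sum is its identity term. One sees this by integrating over the columns of $U$ from right to left.
So the norm unfolds to $U(\A)\backslash G(\A)^1$, and the finite places give the second integral in \eqref{local}.

The functions $e(-T\mu_w^\beta)\chi_1e^{i\nu\cdot b}$ are bounded. Hence the archimedean integral is $O(\eta^{2(N-d)}R^{-r})$, and it vanishes unless $m\asymp X$.
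For each $\nu$ the total is $O(X\eta^{2(N-d)}R^{-r})=O(\cV)$. Now integrate over $\nu$.
\end{proof}

For a small row vector $\xi\in E_\infty^n$ and for $f$ supported in $\supp\chi$, define
$$\mathsf S_\xi f(b)=|1+c_1|^{-\frac{n-1}2}\,\psi(Rc_2)\,f\big(\diag(1+c_1,1,\dots,1)\,b\big),\qquad(c_1,\dots,c_n)=\xi b^{-1}.$$

\begin{lemma}\label{invariance}
Let $x\in\cL_g$, and suppose that $\xi=R^{1-n}xg_w^{-1}$ is sufficiently small. Then $\Theta_w(g;\mathsf S_\xi f)=\Theta_w(g;f)$.
\end{lemma}

\begin{proof}
Write $x=v'g_\infty$ with $v'g_\fin\in\cO$. Since $u\,{}^te_1={}^te_1$ for $u\in U$, the map $\gamma\mapsto\gamma+{}^te_1v'$ permutes the $U(E)$-orbits of matrices with last row $v$.
It leaves $\int\Psi(u\gamma g_\fin)\overline{\psi(u)}\dd u$ unchanged. It sends $\gamma g_\infty g_w^{-1}=uab$ to
$$ua\,(b+{}^te_1\xi)=ua\,u'\diag(1+c_1,1,\dots,1)\,b,$$
where $u'\in U_\infty$ has first row $(1,c_2,\dots,c_n)$ and agrees with the identity elsewhere.
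In particular, the map and its inverse preserve invertibility on the terms that contribute.

We have $\psi(au'a^{-1})=\psi(Rc_2)$. By the product formula, $|\det\gamma g_\fin|$ is multiplied by $|1+c_1|^{-1}$.
So the substitution turns the sum $\Theta_w(g;f)$ into the sum $\Theta_w(g;\mathsf S_\xi f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sum2}]
As for Theorem \ref{sum1}, it is enough to treat $S^\Sigma(X,T)$ with $\omega$ as in Section \ref{unfolded}. By Lemma \ref{poincare}, it is enough to show that
\begin{equation}\label{goal}
I_0\ll X^{-\delta_1/4}\,\cV R^r.
\end{equation}
The integral over $\nu$ in $I_0$ is $O(\|\ell_g\|\|\cF_{g,w}\|)$, by Lemma \ref{diffop} and the analogue of \eqref{interpolation}.
By \eqref{bad}, \eqref{parseval} and Cauchy--Schwarz, the bad $g$ contribute $O(\eta\cV R^r)$.

Let $g$ be good. By Lemma \ref{progression}, there is $x\in\cL_g$ with $x=\eta^2V(\alpha e_1+O(\eta^2))$. Put $\xi=R^{1-n}xg_w^{-1}$. Then
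\begin{equation}\label{c1}
\|\xi\|\ll\eta^2R^{1-n},\qquad c_1=\eta^2R^{1-n}\Big(\frac{V\alpha}{z\,b_{11}}+O(\eta^2)\Big).
\end{equation}
For $1\leq l\leq L=\lfloor1/\eta\rfloor$, define
$$\phi_{l,w}(b)=T\mu_w(b)^\beta\big(|1+lc_1|^\beta-1\big),\qquad
\mathsf O_w=\frac1L\sum_{l=1}^Le(-\phi_{l,w})\,\mathsf S_{l\xi}.$$
Apply Lemma \ref{invariance} to the vectors $lx$ and the function $e(-T\mu_w^\beta)f$. It gives $\cF_{g,w}(f)=\cF_{g,w}(\mathsf O_wf)$ for $f$ supported in $\supp\chi$.
So the integrand of $I_0$ equals
$$\sum_{w\in\cL_g^+\cap\cC}(\ell_g\otimes\overline{\cF_{g,w}})(\cT^0_w),\qquad\cT^0_w=\pi(g_w)^{-1}\,\iota\,\big(\mathsf O_w\,\omega(\mu_w)\,C\big)^*.$$

All derivatives of $\phi_{l,w}$ in $b$ are $O(\eta R)$, so $\|\Delta^2\cT^0_w\Delta_0^2\|\ll1$.
Regard the $\cT^0_w$ together as one operator from $\bigoplus_wL^2(\R^r)$ to $\pi_\infty$. The proof of \eqref{interpolation} then bounds the integrand by a constant times
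\begin{equation}\label{row}
\|\ell_g\|\Big(\sum_w\|\cF_{g,w}\|^2\Big)^{1/2}\,\cV^{1/4}\,\Big\|\sum_w\cT^0_w\cT_w^{0*}\Big\|^{1/4}.
\end{equation}
By \eqref{trace} and \eqref{parseval}, the bound \eqref{goal} will follow once we show that
\begin{equation}\label{gram}
\Big\|\sum_{w\in\cL_g^+\cap\cC}\cT^0_w\cT_w^{0*}\Big\|\ll X^{-\delta_1}\cV.
\end{equation}

We have $\|(\mathsf S_{l\xi}-1)f\|\ll\|l\xi\|(R\|f\|+\|\nabla f\|)$ and $\|l\xi\|\ll\eta/R$. Hence $\|(\mathsf S_{l\xi}-1)\omega(\mu_w)C\|\ll\eta$, and we may drop $\mathsf S_{l\xi}$ from $\mathsf O_w$.
Let $w(s)$ and $P(s)$ be as in the proof of Lemma \ref{right}, and put $B=\omega(\mu_w)C\iota^*$. As in that proof, Lemmas \ref{model} and \ref{bch}(i) give, for $0\leq s\leq\eta$,
$$\cT^0_{w(s)}\cT^{0*}_{w(s)}=\frac1{L^2}\sum_{l,l'}B^*\,e^{iP(s)/h}\,e\big(\phi_{l,w(s)}-\phi_{l',w(s)}\big)\,e^{-iP(s)/h}\,B+O(\eta).$$
The terms with $l=l'$ contribute $O(\eta)$.

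For $l\neq l'$, put $t=|l-l'|\eta^2R$, so that $\eta^{-2}\leq t\leq\eta/h$.
Since $|T|=R^n$, it follows from \eqref{c1} that $2\pi(\phi_{l,w(s)}-\phi_{l',w(s)})=t\,(H_0(s)+O_\cA(\eta))$, where
$$H_0(s)=\pm2\pi\beta\,|z/V+s\alpha|^{n\beta}\,|\det b|^\beta\,\operatorname{Tr}_{E_\infty/\R}\frac{\alpha}{(z/V+s\alpha)\,b_{11}}.$$
By Lemma \ref{bch}(i), conjugation by $e^{iP(s)/h}$ changes only the term $O_\cA(\eta)$ in the exponent, up to an error $O(\eta)$ in norm.

At $z=V$ and $b=1$, the function $H_0$ equals $\pm\frac{2\pi}n\,\partial_s|1+s\alpha|^{n\beta}$. By \eqref{alpha} and continuity, Lemma \ref{vdc} applies.
Together with Lemma \ref{progression}, it gives \eqref{gram}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{landau2}]
Since $\lambda(m)\ll m^\varepsilon$, the smoothing in Proposition \ref{voronoi} can be removed at the cost $O(x^{1+\varepsilon}\tau)$.
It remains to find a power saving in $S(X,T)$ for $\beta=1/D$ and $|T|=X^{2/(D-1)+O(\delta_0)}$, with $\delta_0$ small.

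We use the classical van der Corput estimate \cite[Chapter V]{titchmarsh}. It gives a power saving in $\sum e(T'(m/Y)^\beta)$ whenever $\log|T'|\asymp\log Y$, where $m\asymp Y$ runs over an interval in a fixed residue class.
Write $m=m_1\cdots m_k$ and apply smooth dyadic partitions, so that $m_i\asymp X_i$. Let $X_i$ be the largest of these ranges, and let $c>0$ be small in terms of $D$.

Suppose that $X_i\geq X^{1-c}$, and fix the other variables. Put $d_i=[E_i:\Q]$. Since the case $k=1$, $E_1=\Q$ is excluded, we have $d_i(n_i-1)\leq D-2$ and $0<n_i\beta<1$.
If $n_i\geq2$, Theorem \ref{sum2} applies to the sum over $m_i$.
If $n_i=1$, then $\lambda_{\pi_i}(m)$ is a Dirichlet character times $m^{it}$, and the classical estimate applies.

Otherwise $X^{1/k}\ll X_i<X^{1-c}$, and the product $m'$ of the other variables has size $X/X_i>X^c$.
Apply Cauchy--Schwarz in $m'$ and expand the square into pairs $m_i,\tilde m_i$.
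The pairs with $|m_i-\tilde m_i|\leq X_iX^{-1/D}$ form a proportion $O(X^{-1/D})$ of all pairs.
For the other pairs, the phase of the sum over $m'$ has size $\gg|T|X^{-1/D}$ and $\ll|T|$. The classical estimate and partial summation give a power saving.
\end{proof}

\begin{remark}
If $k=1$ and $E_1\neq\Q$, the Ramanujan bound is used only to remove the smoothing. The conclusion of Proposition \ref{voronoi} therefore holds for every cuspidal $\pi$ on $\GL_n$, $n\geq2$, over a number field other than $\Q$.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{baruch} E. M. Baruch, A proof of Kirillov's conjecture, Ann. of Math. 158 (2003).
\bibitem{br} J. Bernstein and A. Reznikov, Sobolev norms of automorphic functionals, Int. Math. Res. Not. (2002).
\bibitem{brumley} F. Brumley, appendix to K. Soundararajan and J. Thorner, Weak subconvexity without a Ramanujan hypothesis, Duke Math. J. 168 (2019).
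\bibitem{cn} K. Chandrasekharan and R. Narasimhan, Functional equations with multiple gamma factors and the average order of arithmetical functions, Ann. of Math. 76 (1962).
\bibitem{cogdell} J. W. Cogdell, Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$, in Lectures on Automorphic $L$-functions, Fields Inst. Monogr. 20, 2004.
\bibitem{corbett} A. Corbett, Vorono\"{\i} summation for $\GL_n$: collusion between level and modulus, Amer. J. Math. 143 (2021).
\bibitem{fi} J. Friedlander and H. Iwaniec, Summation formulae for coefficients of $L$-functions, Canad. J. Math. 57 (2005).
\bibitem{gj} R. Godement and H. Jacquet, Zeta Functions of Simple Algebras, Lecture Notes in Math. 260, 1972.
\bibitem{huang} B. Huang, On the Rankin--Selberg problem, Math. Ann. 381 (2021); part II, arXiv:2307.11479.
\bibitem{hsz} B. Huang, Q. Sun and H. Zhang, Analytic twists of $\GL_2\times\GL_2$ automorphic forms, arXiv:2108.09410.
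\bibitem{jacquet} H. Jacquet, Distinction by the quasi-split unitary group, Israel J. Math. 178 (2010).
\bibitem{js} H. Jacquet and J. Shalika, On Euler products and the classification of automorphic representations I, Amer. J. Math. 103 (1981).
\bibitem{jutila} M. Jutila, Lectures on a Method in the Theory of Exponential Sums, Tata Institute, 1987.
\bibitem{kemarsky} A. Kemarsky, A note on Kirillov model for representations of $\GL_n(\mathbb C)$, arXiv:1412.0406.
\bibitem{kostant} B. Kostant, On Whittaker vectors and representation theory, Invent. Math. 48 (1978).
\bibitem{landau} E. Landau, \"Uber die Anzahl der Gitterpunkte in gewissen Bereichen II, Nachr. Ges. Wiss. G\"ottingen (1915).
\bibitem{linsun} Y. Lin and Q. Sun, Analytic twists of $\GL_3\times\GL_2$ automorphic forms, arXiv:1912.09772.
\bibitem{lrs} W. Luo, Z. Rudnick and P. Sarnak, On the generalized Ramanujan conjecture for $\GL(n)$, Proc. Sympos. Pure Math. 66, part 2 (1999).
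\bibitem{mv} P. Michel and A. Venkatesh, The subconvexity problem for $\GL_2$, Publ. Math. IH\'ES 111 (2010).
\bibitem{ms} S. D. Miller and W. Schmid, Automorphic distributions, $L$-functions, and Voronoi summation for $\GL(3)$, Ann. of Math. 164 (2006).
\bibitem{muellerspeh} W. M\"uller and B. Speh, Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$, Geom. Funct. Anal. 14 (2004).
\bibitem{munshi} R. Munshi, The circle method and bounds for $L$-functions III, J. Amer. Math. Soc. 28 (2015).
\bibitem{nelson} P. D. Nelson, Bounds for standard $L$-functions, arXiv:2109.15230.
\bibitem{nv} P. D. Nelson and A. Venkatesh, The orbit method and analysis of automorphic forms, Acta Math. 226 (2021).
\bibitem{titchmarsh} E. C. Titchmarsh, The Theory of the Riemann Zeta-Function, 2nd ed., Oxford, 1986.
\bibitem{zhou} F. Zhou, The Voronoi formula on $\GL(3)$ with ramification, arXiv preprint, 2018.
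\bibitem{zworski} M. Zworski, Semiclassical Analysis, Grad. Stud. Math. 138, 2012.
\end{thebibliography}

\end{document}
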